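\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\bar\eta}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
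\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Anchored Nash inequalities for asymmetric exclusion]{Anchored Nash inequalities and relaxation to equilibrium for asymmetric exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an anchored Nash inequality for increasing functions of a Bernoulli field on $\Z^d$. It implies that for every irreducible translation invariant exclusion process, reversible or not, the variance of $P_tf$ is $O(t^{-d/2})$ for all local functions $f$. For finite range jumps and $d\ge3$ we obtain the exact asymptotics of this variance and of the space-time correlations, including a local limit theorem for the second class particle. For $d\le 2$ we show that a non-zero drift makes the relaxation strictly faster.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A particle system on $\Z^d$ that conserves the number of particles relaxes slowly. If $P_t$ is its semigroup and $f$ is a local function, fluctuating hydrodynamics suggests that the equilibrium variance of $P_tf$ behaves like an explicit constant times $t^{-d/2}$ whenever the system is diffusive. For \emph{reversible} dynamics this is well understood. Bertini and Zegarlinski \cite{BZ99} treated symmetric exclusion by a version of the method of Nash \cite{Na58}. Janvresse, Landim, Quastel and Yau \cite{JLQY99} found the exact asymptotics for symmetric zero range processes. Further models were studied in \cite{LY03,CCR05}, and Gu and Yang \cite{GY25} recently obtained the exact asymptotics for reversible non-gradient exclusion processes.

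The basic \emph{non-reversible} model is the asymmetric exclusion process. It was predicted in \cite{vBKS85} to be diffusive for $d\ge3$ and superdiffusive for $d\le2$. For $d\ge3$, Landim and Yau \cite{LY97} constructed the diffusion matrix, and Chang, Landim and Olla \cite{CLO01} proved that the density fluctuation field converges to an Ornstein--Uhlenbeck process. These results concern quantities that are averaged over space or time. They do not control the relaxation of a local function, or the two-point function at a given site and time. To the best of our knowledge, even the upper bound of order $t^{-d/2}$ has been open for the asymmetric process in $d\ge 3$.

Our approach comes from random walks in degenerate environments. Mourrat and Otto \cite{MO16} introduced \emph{anchored} Nash inequalities, and Andres, Chen, Slowik and Yin \cite{ACSY26} extended them to non-local operators and general speed measures. These inequalities are proved on two scales. A ball of radius $R$ around an anchor point is covered by boxes of side $r$, and a Poincar\'e inequality replaces the function by its averages over the boxes. The region outside the ball is paid for by a weighted norm, which can be controlled along the evolution.

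We carry this scheme over to the configuration space of the exclusion process and use it to solve the relaxation problem in $d\ge3$. Box averages become conditional expectations given the number of particles in each box. The $\ell^1$-norm becomes a functional that the dynamics conserves exactly, and the anchor is a point moving along the characteristic.

\subsection{The model}
Let $d\ge1$ and $\Omega=\{0,1\}^{\Z^d}$, with the coordinatewise order. Let $\nu_\alpha$ be the Bernoulli product measure of density $\alpha\in[0,1]$. We fix $\rho\in(0,1)$ and put
\[
 \nu=\nu_\rho,\qquad \chi=\rho(1-\rho),\qquad \be_x=\eta_x-\rho .
\]
The norms $\|\cdot\|_q$ and the variance refer to $\nu$. A function on $\Omega$ is \emph{local} if it depends on finitely many coordinates. We write $\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$, where $\eta^{x,y}$ is $\eta$ with the coordinates $x$ and $y$ exchanged. Further, $D_xf$ is the increment of $f$ when $\eta_x$ is changed from $0$ to $1$, and
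\[
 \cD=\Bigl\{f\in C(\Omega):\ \tn{f}:=\sum_x\sup_\Omega|D_xf|<\infty\Bigr\}.
\]
Given rates $p(x,y)\ge0$, the generator and the Dirichlet form are
\[
 Lf=\sum_{x,y}p(x,y)\,\eta_x(1-\eta_y)\,\nabla_{x,y}f,
 \qquad
 \cE(f)=\frac14\sum_{x,y}p(x,y)\,\|\nabla_{x,y}f\|_2^2 .
\]
For $r\in\N$ let $\cQ_r$ be the partition of $\Z^d$ into the \emph{blocks} $rj+\{0,\dots,r-1\}^d$, $j\in\Z^d$. For a block $Q$, let $\Pi_Qf$ be the average of $f$ over all permutations of the coordinates in $Q$.

\begin{assumption}\label{ass:gen}
\begin{enumerate}[(i)]
\item We have $\sum_yp(x,y)=\sum_yp(y,x)$ for every $x$, and these sums are bounded in $x$.
\item There are $\beta\in(0,2]$ and $C_{\rm P}<\infty$ such that, for all $r\in\N$ and all local $f$,
\begin{equation}\label{eq:poincare}
 \sum_{Q\in\cQ_r}\|f-\Pi_Qf\|_2^2\le C_{\rm P}\,r^\beta\,\cE(f).
\end{equation}
\end{enumerate}
\end{assumption}

We recall the standard consequences of (i), see \cite[Theorem~I.3.9 and Section~VIII.2]{Li85}. The operator $L$ generates a Feller process $(\eta(t))_{t\ge0}$. Its semigroup $P_t$ preserves $\cD$ and the class of increasing functions, and every $\nu_\alpha$ is invariant. The adjoints $L^*$ and $P_t^*$ in $L^2(\nu)$ correspond to the rates $p(y,x)$, which have the same Dirichlet form. For $f\in\cD$ we have $\cE(f)=-\nu(fLf)$, so that
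\begin{equation}\label{eq:energy}
 \partial_t\Var(P_tf)=-2\,\cE(P_tf).
\end{equation}
We write $\bP$ and $\bE$ for the process started from $\nu$.

Take two initial configurations that differ only at $x$ and are distributed according to $\nu$ elsewhere. Under the basic coupling they differ at exactly one site at all times. This site is the \emph{second class particle}, and its transition probability is the normalised two-point function
\begin{equation}\label{eq:q}
 q(t,x,y)=\nu(D_xP_t\eta_y)=\chi^{-1}\,\bE\bigl[\be_x(0)\,\be_y(t)\bigr].
\end{equation}

\begin{remark}\label{rem:ass}
The spectral gap bounds for the Bernoulli--Laplace model \cite{DS87} and for symmetric exclusion in a cube \cite{Qu92} give, for $Q\in\cQ_r$,
\[
 \|f-\Pi_Qf\|_2^2\le r^{-d}\sum_{x,y\in Q}\|\nabla_{x,y}f\|_2^2,
 \qquad
 \|f-\Pi_Qf\|_2^2\le c\,r^2\sum_{\substack{x,y\in Q\\|x-y|=1}}\|\nabla_{x,y}f\|_2^2 .
\]
By the first bound, \eqref{eq:poincare} holds if $p(x,y)+p(y,x)\ge c|x-y|^{-d-\beta}$ for $x\ne y$. By the second, it holds with $\beta=2$ if
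\begin{equation}\label{eq:nn}
 \sum_{|x-y|=1}\|\nabla_{x,y}f\|_2^2\le c\,\cE(f).
\end{equation}
This is the case if $p(x,y)=p(y-x)$ and the support of $p(\cdot)$ generates the group $\Z^d$. Indeed, for distinct points $x_0,\dots,x_n$ we can factor the transposition of $x_0$ and $x_n$ and use exchangeability to get $\|\nabla_{x_0,x_n}f\|_2\le2\sum_i\|\nabla_{x_{i-1},x_i}f\|_2$.
\end{remark}

\subsection{Main results}
For $f\in\cD$ define
\[
 \tilde f(\alpha)=\nu_\alpha(f),\qquad
 \Lambda(f)=\sup_{0<\alpha<1}|\tilde f'(\alpha)|,\qquad
 I_x(f)=\nu(D_xf).
\]
Since all the measures $\nu_\alpha$ are invariant,
\begin{equation}\label{eq:conserved}
 \Lambda(P_tf)=\Lambda(f),\qquad t\ge0 .
\end{equation}
If $U$ is a finite union of blocks of $\cQ_r$, let $\Pi_{r,U}f$ be the conditional expectation of $f$ under $\nu$ given the number of particles in each block of $U$. In particular $\Pi_{r,\emptyset}f=\nu(f)$.

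\begin{theorem}[Anchored Nash inequality]\label{thm:nash}
Let Assumption~\ref{ass:gen} hold. There is an absolute constant $C_1\ge1$ such that, for every increasing $f\in\cD$, every $r\in\N$ and every finite union $U$ of blocks of $\cQ_r$,
\begin{equation}\label{eq:anchored}
 \|f-\Pi_{r,U}f\|_2^2\le C_{\rm P}\,r^\beta\,\cE(f)
 +C_1\,r^{-d}\,\Lambda(f)^{3/2}\Bigl(\sum_{x\notin U}I_x(f)\Bigr)^{1/2}.
\end{equation}
In particular,
\begin{equation}\label{eq:nash}
 \Var(f)\le C_{\rm P}\,r^\beta\,\cE(f)+C_1\,r^{-d}\,\Lambda(f)^2 .
\end{equation}
\end{theorem}

The first consequence requires neither reversibility nor translation invariance, and it allows jumps of unbounded range.

\begin{theorem}[Variance and heat kernel upper bounds]\label{thm:upper}
Let Assumption~\ref{ass:gen} hold. There is $C_2=C_2(d,\beta,C_{\rm P})$ such that, for all $f\in\cD$, $x,y\in\Z^d$ and $t>0$,
\begin{equation}\label{eq:upper}
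 \Var(P_tf)\le C_2\,\tn{f}^2\,t^{-d/\beta},
 \qquad
 q(t,x,y)\le C_2\,\chi^{-1}\,t^{-d/\beta}.
\end{equation}
\end{theorem}

\begin{remark}
(i) For $f=\sum_xh(x)\eta_x$ with $h\ge0$ we have $I_x(f)=h(x)$, $\Lambda(f)=\sum_xh(x)$ and $\Var(f)=\chi\sum_xh(x)^2$. So \eqref{eq:nash} contains the classical Nash inequality on $\Z^d$. If $U$ contains the ball of radius $R$ around a point $o$, the last sum in \eqref{eq:anchored} is at most $R^{-m}\sum_x|x-o|^mI_x(f)$ for every $m>0$. This is the counterpart of the weighted norm in \cite{MO16,ACSY26}. In contrast to those papers, we keep the block averages near the anchor on the left-hand side. Then \eqref{eq:anchored} says that $f$ is close to a function of a few particle numbers, and this is what yields exact asymptotics.

(ii) Nash inequalities for particle systems, involving a functional that does not grow along the semigroup, go back to Liggett \cite{Li91}. In \cite{BZ99} the functional is $\tn{\cdot}$, which the symmetric exclusion semigroup contracts. No such contraction is available in the asymmetric case. The conserved functional $\Lambda$ vanishes on many non-constant functions, and it becomes useful only after restricting to increasing ones.

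(iii) The block averages are controlled by a sharp threshold argument. The principle that symmetric increasing events have narrow thresholds is familiar from \cite{FK96}, and related inequalities for continuous product measures appear in \cite{KMS12}. The version needed here is elementary.
\end{remark}

\subsection{Application to the asymmetric exclusion process of finite range}
Let $\tau_x$ be the translation acting on functions, so that $\tau_x\eta_y=\eta_{x+y}$.

\begin{assumption}\label{ass:asep}
We have $p(x,y)=p(y-x)$, where $p(\cdot)$ is a probability measure on $\Z^d\setminus\{0\}$ whose support is finite and generates the group $\Z^d$.
\end{assumption}

By Remark~\ref{rem:ass}, Assumption~\ref{ass:gen} then holds with $\beta=2$. We put
\[
 \mu=\sum_zz\,p(z),\qquad v=(1-2\rho)\,\mu ,
\]
and denote by $Z_t$ the second class particle started at $0$. For $d\ge3$ let $\Sigma$ be the positive definite matrix that governs the equilibrium fluctuations, see Theorem~\ref{thm:clo} below. Let $\gamma_t$ be the centred Gaussian density on $\R^d$ with covariance $t\Sigma$.

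\begin{theorem}[Exact relaxation and local limit theorem]\label{thm:exact}
Let $d\ge3$, let Assumption~\ref{ass:asep} hold, and let $f,g$ be local. Then, as $t\to\infty$,
\begin{equation}\label{eq:linear}
 \Bigl\|P_tf-\nu(f)-\tilde f'(\rho)\sum_x\gamma_t(x+vt)\,\be_x\Bigr\|_2=o(t^{-d/4}).
\end{equation}
Consequently,
\begin{equation}\label{eq:var}
 \lim_{t\to\infty}t^{d/2}\Var(P_tf)=\frac{\chi\,\tilde f'(\rho)^2}{(4\pi)^{d/2}\sqrt{\det\Sigma}},
\end{equation}
and, uniformly in $x\in\Z^d$,
\begin{equation}\label{eq:cov}
 \Cov\bigl(\tau_xf(\eta(t)),\,g(\eta(0))\bigr)=\chi\,\tilde f'(\rho)\,\tilde g'(\rho)\,\gamma_t(x-vt)+o(t^{-d/2}).
\end{equation}
In particular,
\[
 \lim_{t\to\infty}\ \sup_{x\in\Z^d}\ t^{d/2}\,\bigl|\bP[Z_t=x]-\gamma_t(x-vt)\bigr|=0 .
\]
\end{theorem}

\begin{theorem}[Faster relaxation in low dimensions]\label{thm:low}
Let $d\le2$, let Assumption~\ref{ass:asep} hold, and suppose that $\mu\ne0$. Then, for every $f\in\cD$,
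\[
 \lim_{t\to\infty}t^{d/2}\Var(P_tf)=0
 \qquad\text{and}\qquad
 \lim_{t\to\infty}\ \sup_{x\in\Z^d}\ t^{d/2}\,\bP[Z_t=x]=0 .
\]
\end{theorem}

Thus, for every finite range exclusion process with drift, $t^{d/2}\Var(P_t\eta_0)$ converges, and the limit is positive if and only if $d\ge3$.

\begin{remark}
(i) Formula \eqref{eq:var} is the non-reversible analogue of the asymptotics in \cite{JLQY99,GY25}. We use the theorem of \cite{CLO01} as an input, and this is the only place where $d\ge3$ is needed.

(ii) Superdiffusivity in $d\le2$ was established for the second moment of $Z_t$, in the sense of Laplace transforms, in \cite{LQSY04,Ya04,QV07}. Such bounds do not exclude that $Z_t$ stays in a window of size $\sqrt t$ with positive probability, whereas Theorem~\ref{thm:low} does. For nearest neighbour jumps in $d=1$ much finer information on $Z_t$ is known, see e.g.\ \cite{BS10}. The predictions of \cite{vBKS85} correspond to the rates $t^{-2/3}$ in $d=1$ and $t^{-1}(\log t)^{-1/3}$ in $d=2$. We do not prove these rates.
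\end{remark}

Theorem~\ref{thm:nash} is proved in Section~\ref{sec:nash} and Theorem~\ref{thm:upper} in Section~\ref{sec:upper}. Sections~\ref{sec:exact} and~\ref{sec:low} treat $d\ge3$ and $d\le2$, respectively. Two elementary lemmas are deferred to the appendix. The letter $c$ stands for finite positive constants that do not depend on time and may differ between lines.

\section{Anchored Nash inequality}\label{sec:nash}

\subsection{Preliminaries}\label{sec:prelim}
For $f\in\cD$ let $f_n$ be obtained from $f$ by setting all coordinates outside $[-n,n]^d$ equal to zero. Then $f_n$ is local, and it is increasing if $f$ is. Moreover $f_n\to f$ uniformly, and $\tn{f_n-f}\to0$ by dominated convergence. The seminorms $\cE(\cdot)^{1/2}$, $\Lambda$ and $\sum_x|I_x(\cdot)|$ are bounded by multiples of $\tn{\cdot}$. Hence it suffices to prove the inequalities of this section for local functions. The same approximation extends the Margulis--Russo formula
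\begin{equation}\label{eq:russo}
 \tilde f'(\alpha)=\sum_x\nu_\alpha(D_xf)
\end{equation}
to $f\in\cD$. In particular $\sum_xI_x(f)\le\Lambda(f)$.

\subsection{Increasing functions of block sums}

\begin{lemma}\label{lem:L1}
Let $W_1,\dots,W_J$ be disjoint, finite, non-empty sets. Let $F$ be a local increasing function that is invariant under permutations of each $W_j$. For $\alpha\in(0,1)$, let $\eta$ have law $\nu_\alpha$, and let $\eta'$ be obtained by resampling the coordinates in $\bigcup_jW_j$ independently. Then
\begin{equation}\label{eq:L1}
 \mathrm E\,|F(\eta)-F(\eta')|\le6\sum_{j=1}^J|W_j|^{-1/2}\sum_{x\in W_j}\nu_\alpha(D_xF).
\end{equation}
\end{lemma}

\begin{proof}
By conditioning on the other coordinates, we may assume that $F$ depends only on those in $\bigcup_jW_j$. Each side of \eqref{eq:L1} is the integral over $s\in\R$ of the same expression for $\one_{\{F>s\}}$. So we may assume that $F=\one_A$, and then the left-hand side equals $2\Var_{\nu_\alpha}(\one_A)$.

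By the Efron--Stein inequality, this variance is at most the sum over $j$ of the expected conditional variances given the coordinates outside $W_j$. Given these coordinates, $A$ is trivial or of the form $\{\sum_{x\in W_j}\eta_x\ge k\}$. By Lemma~\ref{lem:binomial} and \eqref{eq:russo}, its conditional variance is at most $3|W_j|^{-1/2}$ times the conditional expectation of $\sum_{x\in W_j}D_x\one_A$.
\end{proof}

This is an $L^1$ bound. We upgrade it by using it at all densities.

\begin{lemma}\label{lem:tails}
Let $F$ be local, increasing and invariant under permutations of each block of $\cQ_r$. Put $\kappa=r^{d/2}/3$. Then, for all $u\ge0$,
\[
 \nu\bigl(|F-\nu(F)|>(u+4)\,\Lambda(F)/\kappa\bigr)\le2e^{-u}.
\]
In particular $\|F-\nu(F)\|_3\le C_3\,r^{-d/2}\Lambda(F)$ with an absolute constant $C_3$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(F)$. If $\Lambda=0$, then $\min F=\tilde F(0)=\tilde F(1)=\max F$, so assume $\Lambda>0$. Let
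\[
 A=\{F>\nu(F)+(u+4)\Lambda/\kappa\},\qquad \alpha_1=\rho+u/\kappa .
\]
We apply Lemma~\ref{lem:L1} to $F$ and to $\one_A$, with the blocks on which $F$ depends. In view of \eqref{eq:russo} we get, for all $\alpha\in(0,1)$,
\begin{equation}\label{eq:threshold}
 \nu_\alpha\bigl(|F-\tilde F(\alpha)|\bigr)\le\frac{2\Lambda}\kappa,
 \qquad
 \frac{\mathrm d}{\mathrm d\alpha}\nu_\alpha(A)\ge\kappa\,\nu_\alpha(A)\bigl(1-\nu_\alpha(A)\bigr).
\end{equation}
If $\alpha_1\ge1$, then $\max F=\tilde F(1)\le\nu(F)+u\Lambda/\kappa$, so $A$ is empty. If $\alpha_1<1$, then $\tilde F(\alpha_1)\le\nu(F)+u\Lambda/\kappa$. The first bound in \eqref{eq:threshold} and Markov's inequality give $\nu_{\alpha_1}(A)\le1/2$. Unless $A$ is empty, the second bound says that $\log\bigl(\nu_\alpha(A)/(1-\nu_\alpha(A))\bigr)$ has derivative at least $\kappa$. This function is non-positive at $\alpha_1$, hence at most $-u$ at $\rho$. Thus $\nu(A)\le e^{-u}$.

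For the lower tail, apply this to $\eta\mapsto-F(1-\eta)$ at density $1-\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nash}]
Let $f$ be local and increasing, and let $F=\prod_{Q\in\cQ_r}\Pi_Qf$. Only finitely many factors act non-trivially. The $\Pi_Q$ are commuting orthogonal projections, so \eqref{eq:poincare} gives
\begin{equation}\label{eq:fF}
 \|f-F\|_2^2\le\sum_{Q\in\cQ_r}\|f-\Pi_Qf\|_2^2\le C_{\rm P}\,r^\beta\cE(f).
\end{equation}
The function $F$ is an average of copies of $f$ with the coordinates permuted inside blocks. Hence it is increasing, and
\begin{equation}\label{eq:same}
 \Lambda(F)=\Lambda(f),\qquad I_x(F)=r^{-d}\sum_{y\in Q}I_y(f)\quad\text{for }x\in Q\in\cQ_r .
\end{equation}
The function $F_U=\Pi_{r,U}f$ is obtained from $F$ by integrating out the coordinates outside $U$. It is therefore an increasing function of the particle numbers in the blocks of $U$, and Lemma~\ref{lem:tails} gives
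\begin{equation}\label{eq:L3}
 \|\Pi_{r,U}f-\nu(f)\|_3\le\|F-\nu(f)\|_3\le C_3\,r^{-d/2}\Lambda(f).
\end{equation}
Lemma~\ref{lem:L1} for the blocks outside $U$, Jensen's inequality and \eqref{eq:same} yield
\[
 \|F-F_U\|_1\le6\,r^{-d/2}\sum_{x\notin U}I_x(f).
\]
By the Cauchy--Schwarz inequality,
\[
 \|F-F_U\|_2^2\le\|F-F_U\|_1^{1/2}\|F-F_U\|_3^{3/2}
 \le C_1\,r^{-d}\Lambda(f)^{3/2}\Bigl(\sum_{x\notin U}I_x(f)\Bigr)^{1/2}.
\]
Since $f-F$ and $F-F_U$ are orthogonal, adding \eqref{eq:fF} proves \eqref{eq:anchored}. The choice $U=\emptyset$ gives \eqref{eq:nash}.
\end{proof}

\subsection{Functions without an influential block}
The following improvement of \eqref{eq:nash} is needed only for Theorem~\ref{thm:low}. It relies on the noise sensitivity theorem of Benjamini, Kalai and Schramm \cite{BKS99}, in the version for bounded functions and biased measures \cite{KK13,ABGM14}. Let $\eta$ have law $\nu$, and let $\eta^s$ be obtained by resampling each coordinate independently with probability $s\in(0,1)$. The theorem states that, for uniformly bounded local functions $G_n$,
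\begin{equation}\label{eq:bks}
 \sum_x\|D_xG_n\|_1^2\to0\quad\Longrightarrow\quad\Cov\bigl(G_n(\eta),G_n(\eta^s)\bigr)\to0 .
\end{equation}

\begin{prop}\label{prop:spread}
Let Assumption~\ref{ass:gen} hold. For every $\eps>0$ there is $\delta>0$ with the following property. If $r\in\N$, if $f\in\cD$ is increasing, and if $\sup_{Q\in\cQ_r}\sum_{x\in Q}I_x(f)<\delta\Lambda(f)$, then
\[
 \Var(f)\le C_{\rm P}\,r^\beta\cE(f)+\eps\,r^{-d}\Lambda(f)^2 .
\]
\end{prop}

\begin{proof}
We may take $f$ local with $\Lambda(f)=1$. Let $F$ be as in \eqref{eq:fF} and put $I_Q=\sum_{x\in Q}I_x(f)$, so that $\sum_QI_Q\le1$. If the claim fails, there is a sequence of pairs $(f,r)$ along which $\sup_QI_Q\to0$ and $r^d\Var(F)\ge\eps$.

Let $G$ be the truncation of $r^{d/2}(F-\nu(F))$ to $[-B,B]$. By Lemma~\ref{lem:tails} we can fix $B$ such that $\Var(G)\ge\eps/4$ along the sequence. The function $G$ is increasing and invariant under permutations of each block. By \eqref{eq:same}, $\|D_xG\|_1\le r^{-d/2}I_Q$ for $x\in Q$. Hence $\sum_x\|D_xG\|_1^2\le\sum_QI_Q^2\to0$, and \eqref{eq:bks} applies.

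On the other hand, condition on the set $W$ of resampled sites and apply Lemma~\ref{lem:L1} to the non-empty sets $W\cap Q$. This gives
\begin{align*}
 \Var(G)-\Cov\bigl(G(\eta),G(\eta^s)\bigr)
 &\le B\,\mathrm E\,|G(\eta)-G(\eta^s)|\\
 &\le6B\sum_Q\mathrm E\bigl[|W\cap Q|^{1/2}\bigr]\,r^{-d/2}I_Q\le6B\sqrt s .
\end{align*}
For small $s$ this contradicts $\Var(G)\ge\eps/4$.
\end{proof}

\section{Variance and heat kernel estimates}\label{sec:upper}

\subsection{Proof of Theorem~\ref{thm:upper}}
Fix $y$ and let $V(t)=\Var(P_t\eta_y)\le1$. The function $P_t\eta_y$ is increasing, and $\Lambda(P_t\eta_y)=1$ by \eqref{eq:conserved}. As long as $V(t)>0$, we apply \eqref{eq:nash} with
\[
 r=\bigl\lceil(2C_1/V(t))^{1/d}\bigr\rceil\le2\,(2C_1/V(t))^{1/d}.
\]
Together with \eqref{eq:energy} this gives $V(t)\le-C_{\rm P}r^\beta V'(t)$. Hence $V'\le-cV^{1+\beta/d}$, and so $V(t)\le c\,t^{-d/\beta}$. The constants depend only on $d$, $\beta$ and $C_{\rm P}$.

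For general $f\in\cD$ put
\begin{equation}\label{eq:lf}
 \ell_f=\sum_y\Bigl(\sup_\Omega|D_yf|\Bigr)\,\eta_y .
\end{equation}
Both $\ell_f+f$ and $\ell_f-f$ are increasing. By Harris' inequality, their images under $P_t$ have non-negative covariance. This means that $\Var(P_tf)\le\Var(P_t\ell_f)$, and therefore
\begin{equation}\label{eq:dominate}
 \Var(P_tf)\le\tn{f}^2\,\sup_y\Var(P_t\eta_y).
\end{equation}
This proves the first bound in \eqref{eq:upper}. It holds for $P_t^*$ as well, and the second bound follows from
\begin{equation}\label{eq:CS}
 \chi\,q(t,x,y)=\nu\bigl(P^*_{t/2}\be_x\cdot P_{t/2}\be_y\bigr)\le\|P^*_{t/2}\be_x\|_2\,\|P_{t/2}\be_y\|_2 .
\end{equation}
The proof is complete. \qed

\subsection{Functions of higher degree}
From now on Assumption~\ref{ass:asep} is in force. For finite $A\subset\Z^d$ and $u\in\cD$, put $\be_A=\prod_{x\in A}\be_x$ and $\hat u(A)=\nu(u\,\be_A)$. The $\be_A$ are orthogonal and have norm at most one, so $\sum_A\hat u(A)^2\le\|u\|_2^2$. We call $|A|$ the \emph{degree} of $\be_A$.

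Write $A\sim B$ if $B$ is obtained by moving one point of $A$ to a neighbouring site outside $A$. The coefficient of $\nabla_{x,y}u$ at $A$ is $\hat u(A^{x,y})-\hat u(A)$, where $A^{x,y}$ is the image of $A$ under the transposition of $x$ and $y$. So \eqref{eq:nn} gives
\begin{equation}\label{eq:dual}
 \sum_{A\sim B}\bigl(\hat u(A)-\hat u(B)\bigr)^2\le c\,\cE(u).
\end{equation}
Let $\cH$ be the linear span of the $\be_A$ with $|A|\ge2$. The next lemma is a form of the Boltzmann--Gibbs principle.

\begin{lemma}\label{lem:BG}
For $h\in\cH$ and $\eps>0$ there is $c(h,\eps)$ such that, for all $u\in\cD$,
\[
 \sum_x\nu(u\,\tau_xh)^2\le\eps\,\|u\|_2^2+c(h,\eps)\,\cE(u).
\]
\end{lemma}

\begin{proof}
It suffices to treat $h=\be_A$. Since $|A|\ge2$, for any $M$ there are sets $B_1,\dots,B_M$ of cardinality $|A|$, no two of which are translates of each other. Then
\[
 \sum_x\hat u(A+x)^2\le\frac2M\sum_{i,x}\hat u(B_i+x)^2+\frac2M\sum_{i,x}\bigl(\hat u(A+x)-\hat u(B_i+x)\bigr)^2 .
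\]
The first term is at most $2\|u\|_2^2/M$. Each $B_i$ is joined to $A$ by a finite path for the relation $\sim$. Hence, by \eqref{eq:dual}, the second term is at most a constant times $\cE(u)$.
\end{proof}

\section{Exact asymptotics in dimension three and higher}\label{sec:exact}

\subsection{The fluctuation field and the anchor}
We use the following theorem of Chang, Landim and Olla \cite{CLO01}, see also \cite[Chapter~7]{KLO12}.

\begin{theorem}[Equilibrium fluctuations]\label{thm:clo}
Let $d\ge3$ and let Assumption~\ref{ass:asep} hold. There is a symmetric positive definite matrix $\Sigma$ such that, under $\bP$ and as $N\to\infty$, the distribution-valued processes
\[
 \cY^N_s(H)=N^{-d/2}\sum_xH\Bigl(\frac{x-vN^2s}N\Bigr)\,\be_x(N^2s)
\]
converge in law, in the Skorokhod topology on bounded time intervals, to the continuous stationary centred Gaussian process with $\bE[\cY_0(G)\cY_s(H)]=\chi\int G\cdot(\gamma_s*H)$.
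\end{theorem}

Write $\gamma=\gamma_1$, let $z_t\in\Z^d$ be a point nearest to $vt$, and put
\[
 Y_t(G)=t^{-d/4}\sum_xG(x/\sqrt t)\,\be_x .
\]
For $G,H\in C_c^\infty(\R^d)$ the theorem implies that, as $t\to\infty$,
\begin{equation}\label{eq:twotime}
 \Bigl(Y_t(G)(\eta(0)),\ \bigl(\tau_{z_t}Y_t(H)\bigr)(\eta(t))\Bigr)\ \Longrightarrow\ \bigl(\cY_0(G),\cY_1(H)\bigr).
\end{equation}
Indeed, with $N=\lfloor\sqrt t\rfloor$ and $s=t/N^2\to1$, the left-hand side differs from $(\cY_0^N(G),\cY_s^N(H))$ by $o(1)$ in $L^2$. Both components have bounded fourth moments, since each is a linear function of independent variables.

For a local function $f$ we study
\[
 \phi_t=t^{d/4}\bigl(\tau_{z_t}P_tf-\nu(f)\bigr),\qquad \zeta_t=\phi_t-\tilde f'(\rho)\,Y_t(\gamma).
\]
Both are bounded in $L^2(\nu)$ by Theorem~\ref{thm:upper}, and our aim is to show that $\|\zeta_t\|_2\to0$. The translation by $z_t$ moves the anchor to the origin. We first control the anchor term in \eqref{eq:anchored}.

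\begin{lemma}\label{lem:anchor}
If $f$ is local and increasing, then
\[
 \lim_{K\to\infty}\ \limsup_{t\to\infty}\sum_{|x|>K\sqrt t}I_x(\tau_{z_t}P_tf)=0 .
\]
\end{lemma}

\begin{proof}
Let $\ell_f$ be as in \eqref{eq:lf}. Since $P_t(\ell_f-f)$ is increasing, \eqref{eq:q} gives
\[
 0\le I_x(\tau_{z_t}P_tf)\le\sum_y\Bigl(\sup_\Omega|D_yf|\Bigr)\,\bP[Z_t-z_t=y-x].
\]
So it suffices to show that $(Z_t-z_t)/\sqrt t$ is tight. By \eqref{eq:twotime} and the fourth moment bound,
\[
 t^{-d/2}\sum_{x,y}G(x/\sqrt t)\,H(y/\sqrt t)\,\bP[Z_t-z_t=y-x]\longrightarrow\int G\cdot(\gamma*H).
\]
Take $G\ge0$ supported in the unit ball with $\int G=1$. Take $H$ between the indicators of the balls of radii $K-2$ and $K-1$. The left-hand side is then at most $(1+o(1))\,\bP[|Z_t-z_t|\le K\sqrt t]$, and the right-hand side tends to one as $K\to\infty$.
\end{proof}

\subsection{Identification of the weak limit}

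\begin{lemma}\label{lem:weak}
For local $f$ and real $G\in C_c^\infty(\R^d)$ we have $\nu(\zeta_t\,e^{iY_t(G)})\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By linearity we may take $f=\be_A$ with $A\ne\emptyset$. Then $\tilde f'(\rho)$ equals $1$ if $|A|=1$, and $0$ otherwise. Put $\Psi_t=e^{iY_t(G)}$ and
\[
 \Theta(H)=i\chi\,e^{-\frac\chi2\int G^2}\int GH .
\]
By the central limit theorem for independent variables, $\nu(Y_t(\gamma)\Psi_t)\to\Theta(\gamma)$. We must therefore show that $\nu(\phi_t\Psi_t)\to\tilde f'(\rho)\,\Theta(\gamma)$.

We claim that, for $t\ge1$,
\begin{equation}\label{eq:Psi}
 \|\tau_x\Psi_t-\Psi_t\|_2\le c\,|x|\,t^{-1/2},\qquad\|L^*\Psi_t\|_2\le c\,t^{-1/2}.
\end{equation}
Let $\Delta_{x,z}=t^{-d/4}\bigl(G((x+z)/\sqrt t)-G(x/\sqrt t)\bigr)$. Then $\sum_x\Delta_{x,z}=0$ and $\sum_x\Delta_{x,z}^2\le c|z|^2/t$, which gives the first bound. For the second, write
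\[
 L^*\Psi_t=\Psi_t\sum_{x,z}p(-z)\,\eta_x(1-\eta_{x+z})\bigl(e^{i\Delta_{x,z}}-1\bigr).
\]
Replacing $e^{i\Delta_{x,z}}-1$ by $i\Delta_{x,z}$ changes the sum by at most $c/t$. The new sum has mean zero, and its variance is at most $c/t$ because the summands have a finite range of dependence. This proves \eqref{eq:Psi}.

Let $u_t=P_t^*\Psi_t$. Then $\|u_t\|_2\le1$ and $\|L^*u_t\|_2\le ct^{-1/2}$. So the real and imaginary parts of $u_t$ have Dirichlet form at most $ct^{-1/2}$.

Now let $H\in C_c^\infty(\R^d)$ be a probability density supported in the ball of radius $\delta$. For $|x|\le\delta\sqrt t$, the first bound in \eqref{eq:Psi} and the boundedness of $\|\phi_t\|_2$ give $|\nu(\phi_t\Psi_t)-\nu((\tau_x\phi_t)\Psi_t)|\le c\delta$. We average this with the weights $t^{-d/2}H(x/\sqrt t)$, whose sum tends to one, and obtain
\[
 \limsup_{t\to\infty}|\nu(\phi_t\Psi_t)-S_t|\le c\delta,
 \qquad
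 S_t=t^{-d/4}\sum_xH(x/\sqrt t)\,\nu\bigl(u_t\,\tau_{x+z_t}\be_A\bigr),
\]
where $c$ does not depend on $\delta$ or $H$.

If $|A|\ge2$, then $S_t\to0$ by the Cauchy--Schwarz inequality and Lemma~\ref{lem:BG}. If $A=\{a\}$, then
\[
 S_t=\bE\Bigl[\Psi_t(\eta(0))\,\bigl(\tau_{z_t+a}Y_t(H)\bigr)(\eta(t))\Bigr]\longrightarrow\Theta(\gamma*H)
\]
by \eqref{eq:twotime}, since the shift by $a$ changes $Y_t(H)$ by $o(1)$ in $L^2$. Letting $\delta\to0$ finishes the proof.
\end{proof}

\subsection{Compactness}
Consider functions $\psi_t\in L^2(\nu)$ indexed by a sequence of times $t\to\infty$. We call this sequence \emph{macroscopic} if, for every $\eps>0$, every subsequence has a further subsequence along which
\[
 \Bigl\|\psi_t-\sum_{l=1}^na_l\,e^{iY_t(G_l)}\Bigr\|_2\le\eps
\]
for some $n$, $a_l\in\mathbb C$ and real $G_l\in C_c^\infty(\R^d)$ that do not depend on $t$. Macroscopic sequences form a vector space. Since $\zeta_t$ is bounded in $L^2$, Lemma~\ref{lem:weak} shows that
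\begin{equation}\label{eq:orth}
 \nu(\zeta_t\psi_t)\to0\qquad\text{for every macroscopic sequence }\psi_t .
\end{equation}
The functions $Y_t(\gamma)$ are macroscopic along any sequence of times. To see this, apply Lemma~\ref{lem:helly} to the identity function of $Y_t(\gamma)$, and then approximate $\gamma$ in $L^2(\R^d)$ by a function in $C_c^\infty(\R^d)$.

\begin{prop}\label{prop:compact}
Let $f$ be local and increasing, and let $M<\infty$. Then $\|\zeta_t\|_2\to0$ along every sequence $t\to\infty$ on which $\cE(P_tf)\le Mt^{-d/2-1}$.
\end{prop}

\begin{proof}
It is enough to show that $\phi_t$ is macroscopic. Then $\zeta_t$ is macroscopic too, and we can take $\psi_t=\zeta_t$ in \eqref{eq:orth}.

For $\delta>0$ and $J\in\N$ let $r=\lceil\delta\sqrt t\,\rceil$. Let $U$ be the union of the blocks $Q_j=rj+\{0,\dots,r-1\}^d$ with $j\in\{-J,\dots,J\}^d$. The function $\phi_t$ is increasing, with $\cE(\phi_t)\le M/t$ and $\Lambda(\phi_t)=t^{d/4}\Lambda(f)$. The anchored Nash inequality \eqref{eq:anchored} gives
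\[
 \|\phi_t-\Pi_{r,U}\phi_t\|_2^2\le C_{\rm P}M\,\frac{r^2}t
 +C_1\delta^{-d}\Lambda(f)^{3/2}\Bigl(\sum_{|x|>J\delta\sqrt t}I_x(\tau_{z_t}P_tf)\Bigr)^{1/2}.
\]
Given $\eps>0$, we first fix $\delta$ small and then, using Lemma~\ref{lem:anchor}, $J$ large, so that the right-hand side is at most $\eps^2$ for large $t$.

Now $\Pi_{r,U}\phi_t$ is an increasing function of the vector
\[
 X_t=\Bigl(r^{-d/2}\sum_{x\in Q_j}\be_x\Bigr)_{j\in\{-J,\dots,J\}^d},
\]
whose dimension does not depend on $t$. We extend this function to an increasing function on the whole Euclidean space by rounding each coordinate to the set of its possible values. The vector $X_t$ converges in law to a non-degenerate Gaussian vector, and $\|\Pi_{r,U}\phi_t\|_3\le C_3\delta^{-d/2}\Lambda(f)$ by \eqref{eq:L3}. By Lemma~\ref{lem:helly}, every subsequence has a further subsequence along which $\|\Pi_{r,U}\phi_t-T(X_t)\|_2\le\eps$ for a fixed trigonometric polynomial $T$.

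Finally, $T$ is Lipschitz. Choose $G_j\in C_c^\infty(\R^d)$ close enough in $L^2(\R^d)$ to $\delta^{-d/2}\one_{\delta j+[0,\delta)^d}$. For large $t$, replacing the $j$-th coordinate of $X_t$ by $Y_t(G_j)$ for every $j$ then changes $T(X_t)$ by at most $\eps$ in $L^2$. So $\phi_t$ is within $3\eps$ of a sum of the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Every local function is a difference of two increasing local functions, so for \eqref{eq:linear} we may assume that $f$ is increasing. Put
\[
 \sigma^2=\lim_{t\to\infty}\|\tilde f'(\rho)Y_t(\gamma)\|_2^2=\chi\,\tilde f'(\rho)^2\int\gamma^2 ,
\]
which is the right-hand side of \eqref{eq:var}.

Let $\eps\in(0,1/2)$. By \eqref{eq:energy} and Theorem~\ref{thm:upper}, for each $t$ there is $s\in[(1-\eps)t,t]$ with $\cE(P_sf)\le c\,\eps^{-1}s^{-d/2-1}$. By Proposition~\ref{prop:compact}, $s^{d/2}\Var(P_sf)\to\sigma^2$ along these times. Since $\Var(P_tf)\le\Var(P_sf)$ and $\eps$ is arbitrary, $\limsup_t\|\phi_t\|_2^2\le\sigma^2$. Moreover,
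\[
 \|\zeta_t\|_2^2=\|\phi_t\|_2^2-\|\tilde f'(\rho)Y_t(\gamma)\|_2^2-2\tilde f'(\rho)\,\nu\bigl(\zeta_tY_t(\gamma)\bigr),
\]
and the last term tends to zero by \eqref{eq:orth}. Hence $\|\zeta_t\|_2\to0$ as $t\to\infty$. We have $t^{-d/4}Y_t(\gamma)=\sum_x\gamma_t(x)\be_x$, and $z_t-vt$ is bounded. Translating by $-z_t$ therefore gives \eqref{eq:linear}, and \eqref{eq:var} follows.

Time reversal shows that the adjoint process satisfies \eqref{eq:twotime} with velocity $-v$ and the same matrix $\Sigma$. So \eqref{eq:linear} holds for $P_t^*$ with $-v$ in place of $v$. Uniformly in $x$, the covariance in \eqref{eq:cov} thus equals
\begin{multline*}
 \nu\Bigl(\bigl(\tau_xP_{t/2}f-\nu(f)\bigr)\bigl(P^*_{t/2}g-\nu(g)\bigr)\Bigr)\\
 =\chi\,\tilde f'(\rho)\,\tilde g'(\rho)\sum_y\gamma_{t/2}(y-x+vt/2)\,\gamma_{t/2}(y-vt/2)+o(t^{-d/2}).
\end{multline*}
The sum is a Riemann sum for $\gamma_t(x-vt)$, with error $O(t^{-(d+1)/2})$ uniformly in $x$. This proves \eqref{eq:cov}. By \eqref{eq:q}, the local limit theorem is the case $f=g=\eta_0$.
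\end{proof}

\section{Faster relaxation in dimensions one and two}\label{sec:low}

In this section $d\le2$ and $\mu\ne0$. We show that at most times $t$ no ball of radius $\sqrt t$ carries a positive fraction of the law of $Z_t$, and then apply Proposition~\ref{prop:spread}.

\subsection{A test function of degree two}
Put $a(y)=\frac12(p(y)-p(-y))$, and let $e_1,\dots,e_d$ be the standard basis. For local $h$ define the seminorm
\[
 \|h\|_-^2=\sup\Bigl\{\sum_x\nu(u\,\tau_xh)^2:\ u\in\cD,\ \cE(u)\le1\Bigr\}\in[0,\infty].
\]
The next lemma adapts the variational argument of \cite{LQSY04}.

\begin{lemma}\label{lem:test}
For every $\eps>0$ there are $g,h_1,\dots,h_d,R\in\cH$ with $\|R\|_-\le\eps$ and
\begin{equation}\label{eq:test}
 Lg=2\chi\sum_ya(y)\,\be_y+R+\sum_{i=1}^d(\tau_{e_i}h_i-h_i).
\end{equation}
\end{lemma}

\begin{proof}
\textsc{Step 1.} Let $\ell$ be the range of $p$. Let $b\colon\Z^d\to\R$ be even and finitely supported, with $b(y)=1$ for $|y|\le2\ell$. We take $g=\sum_{y\ne0}b(y)\be_0\be_y$.

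The function $Lg$ has mean zero. The part of degree two of $L^*\eta_y$ is $-2\sum_za(z)\be_y\be_{y+z}$. Hence $\nu(\be_yLg)=\nu(gL^*\eta_y)=2\chi^2a(y)$, so the first term in \eqref{eq:test} is the part of degree one of $Lg$.

Write $f_1\equiv f_2$ if $f_1-f_2$ is a finite sum of terms $\tau_xh-h$ with $h$ local. Note that $L\eta_0\equiv0$. Put $B=\sum_yb(y)\be_y$. Then $\be_0B-g=\be_0^2$ is an affine function of $\eta_0$, so $Lg\equiv L(\be_0B)$. A jump that changes $\eta_0$ does not change $B$, and therefore $L(\be_0B)=\be_0LB+BL\eta_0$. As $b$ is even, $BL\eta_0\equiv\be_0LB$. With $b_z(y)=b(y+z)-b(y)$ we obtain
\[
 Lg\equiv2\sum_{y,z}p(z)\,b_z(y)\,\be_0\bigl(\chi+(1-\rho)\be_y-\rho\,\be_{y+z}-\be_y\be_{y+z}\bigr).
\]
In every non-zero term the points $0$, $y$, $y+z$ are distinct. For $z$ in the support of $p$ put
\[
 S_z=\sum_yb_z(y)\,\be_0\be_y,\qquad S'_z=\sum_yb_z(y)\,\be_0\be_{y+z},\qquad T_z=\sum_yb_z(y)\,\be_0\be_y\be_{y+z}.
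\]
Since $b_z(-y-z)=-b_z(y)$ and $\be_0\be_{-y}\equiv\be_0\be_y$, we have $S_z'\equiv-S_z$. The projection onto $\cH$ commutes with translations. Projecting and telescoping the translations, we get \eqref{eq:test} with
\[
 R=\sum_zp(z)\,(S_z-S_z'-2T_z).
\]

\textsc{Step 2.} Let $\hat b$ be the Fourier series of $b$. With integrals over $[-\pi,\pi]^d$, put
\[
 \omega(\xi)=\int\frac{\mathrm d\xi'}{|\xi|^2+|\xi'|^2},
 \qquad
 \Gamma(b)=\int|\xi|^2\,\omega(\xi)\,|\hat b(\xi)|^2\,\mathrm d\xi .
\]
We show that $\|R\|_-^2\le c\,\Gamma(b)$, with $c$ independent of $b$. Since $\omega$ is bounded below, $\sum_yb_z(y)^2\le c\,\Gamma(b)$. By the Cauchy--Schwarz inequality,
\[
 \sum_x\nu\bigl(u\,\tau_x(S_z-S'_z)\bigr)^2\le\sum_yb_z(y)^2\sum_w\|\nabla_{w,w+z}u\|_2^2\le c\,\Gamma(b)\,\cE(u).
\]

To treat $T_z$, for $(y,w)\in\Z^{2d}$ let $A(y,w)=\{0,y,y+w\}$ if these three points are distinct. Otherwise let $A(y,w)$ be a three-point set obtained by moving each of them by a distance at most $2$. Then $U_x(y,w)=\hat u(A(y,w)+x)$ belongs to $\ell^2(\Z^{2d})$. Neighbouring points of $\Z^{2d}$ give sets that are joined by a path of bounded length for the relation $\sim$. This relation has bounded degree on three-point sets, and each such set equals $A(y,w)+x$ for boundedly many $(x,y,w)$. So \eqref{eq:dual} yields
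\[
 \sum_x\|\nabla U_x\|^2_{\ell^2}\le c\,\cE(u),
\]
where $\nabla$ is the discrete gradient on $\Z^{2d}$. Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
 \nu(u\,\tau_xT_z)^2=\Bigl(\sum_yb_z(y)\,U_x(y,z)\Bigr)^2
 \le c\iint\frac{|\hat b_z(\xi)|^2}{|\xi|^2+|\xi'|^2}\,\mathrm d\xi\,\mathrm d\xi'\ \|\nabla U_x\|_{\ell^2}^2 .
\]
As $|\hat b_z(\xi)|\le c|\xi||\hat b(\xi)|$, summing over $x$ shows that $\|T_z\|_-^2\le c\,\Gamma(b)$.

\textsc{Step 3.} It remains to make $\Gamma(b)$ small. We have $\omega(\xi)\le c/|\xi|$ for $d=1$ and $\omega(\xi)\le c\log(10/|\xi|)$ for $d=2$. In both cases $|\xi|^2\omega(\xi)$ is bounded and its reciprocal is not integrable. Take $\hat b$ proportional to $\one_{\{|\xi|>\delta\}}/(|\xi|^2\omega(\xi))$, normalised by $b(0)=1$. Then $b\in\ell^2$ is real and even, and $\Gamma(b)\to0$ as $\delta\to0$. Since $\Gamma$ is continuous on $\ell^2$, we can truncate $b$ to a finite support and keep $\Gamma(b)$ small. Finally, $|b(y)-1|^2\le c\,\Gamma(b)$ for $|y|\le2\ell$. So resetting these values to $1$ increases $\Gamma(b)$ by at most a constant factor.
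\end{proof}

\subsection{Spreading of the second class particle}

\begin{lemma}\label{lem:spreading}
As $T\to\infty$,
\[
 \frac1T\int_T^{2T}\sup_{y\in\R^d}\bP\bigl[|Z_t-y|\le\sqrt T\bigr]\,\mathrm dt\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $u_t=P_t^*\be_0$. By Theorem~\ref{thm:upper} and \eqref{eq:energy},
\begin{equation}\label{eq:ut}
 \sup_{t\ge T}\|u_t\|_2^2+\int_T^{2T}\cE(u_t)\,\mathrm dt\le c\,T^{-d/2}.
\end{equation}
For local $h$ put $[h](\xi,t)=\sum_xe^{i\xi\cdot x}\nu(u_t\,\tau_xh)$. Expanding $h$ in the $\be_A$ shows that the norm of $[h](\cdot,t)$ in $L^2([-\pi,\pi]^d)$ is at most $c(h)\|u_t\|_2$, and that $\partial_t[h]=[Lh]$ in this space. By \eqref{eq:q}, $[\be_0]=\chi\varphi$, where $\varphi(\xi,t)=\bE[e^{i\xi\cdot Z_t}]$.

We use the Hilbert norm
\[
 |\Phi|_T^2=T^{d/2-1}\int_T^{2T}\!\!\int_{|\xi|\le T^{-1/2}}|\Phi(\xi,t)|^2\,\mathrm d\xi\,\mathrm dt .
\]
By \eqref{eq:ut}, $|[h]|_T$ is bounded in $T$ for every local $h$. By Lemma~\ref{lem:BG}, it tends to zero if $h\in\cH$. Since $[\tau_yh]=e^{-i\xi\cdot y}[h]$ and $L\eta_0\equiv0$, we also have $|\partial_t\varphi|_T\le cT^{-1/2}$.

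Fix $\eps>0$ and take $g$, $h_j$ and $R$ from Lemma~\ref{lem:test}. Then $|[R]|_T\le c\,\eps\,T^{-1/2}$ by \eqref{eq:ut}, and \eqref{eq:test} reads
\[
 \lambda\varphi=\partial_t[g]-[R]-\sum_{j}(e^{-i\xi_j}-1)[h_j],
\]
where
\[
 \lambda(\xi)=2\chi^2\sum_ya(y)e^{-i\xi\cdot y}=-2i\chi^2\,\mu\cdot\xi+O(|\xi|^3).
\]
We take the scalar product of this identity with $\lambda\varphi$ and integrate the first term by parts in $t$. On the domain of integration $|\lambda|\le cT^{-1/2}$, and the boundary terms are at most $c(g)T^{-3/2}$ by \eqref{eq:ut}. Therefore
\[
 T\,|\lambda\varphi|_T^2\le c(g)\,T^{-1/2}+c\,|[g]|_T+c\,\eps+c\sum_j|[h_j]|_T ,
\]
where $c$ does not depend on $\eps$. Letting $T\to\infty$ and then $\eps\to0$, and rescaling, we find
\[
 \int_1^2\!\!\int_{|\xi|\le1}(\mu\cdot\xi)^2\,\bigl|\varphi(\xi/\sqrt T,sT)\bigr|^2\,\mathrm d\xi\,\mathrm ds\longrightarrow0 .
\]
Since $|\varphi|\le1$ and $\mu\cdot\xi\ne0$ almost everywhere, the integral of $|\varphi(\xi/\sqrt T,sT)|$ over the same domain also tends to zero. The claim now follows from Esseen's concentration inequality, which states that $\sup_y\bP[|X-y|\le1]\le c\int_{|\xi|\le1}|\bE[e^{i\xi\cdot X}]|\,\mathrm d\xi$ for every random vector $X$ in $\R^d$.
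\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By Lemma~\ref{lem:spreading}, \eqref{eq:energy}, Theorem~\ref{thm:upper} and Markov's inequality, there are times $t=t(T)\in[T,2T]$ such that
\[
 \cE(P_t\eta_0)\le c\,T^{-d/2-1}
 \qquad\text{and}\qquad
 \sup_y\bP\bigl[|Z_t-y|\le\sqrt T\bigr]\to0 .
\]
The function $P_t\eta_0$ is increasing, with $\Lambda(P_t\eta_0)=1$ and $I_x(P_t\eta_0)=\bP[Z_t=-x]$. Fix $\delta\in(0,1/2)$ and let $r=\lceil\delta\sqrt T\,\rceil$. Then $\sup_{Q\in\cQ_r}\sum_{x\in Q}I_x(P_t\eta_0)\to0$, and Proposition~\ref{prop:spread} gives
\[
 T^{d/2}\Var(P_{2T}\eta_0)\le T^{d/2}\Var(P_t\eta_0)\le c\,\delta^2+o(1).
\]
As $\delta$ is arbitrary, $\Var(P_t\eta_0)=o(t^{-d/2})$. Both claims follow from this, \eqref{eq:dominate}, \eqref{eq:CS} and Theorem~\ref{thm:upper} for $P_t^*$.
\end{proof}

\appendix
\section{Technical estimates}

The first lemma is an instance of the isoperimetric inequality for log-concave measures on the line, cf.\ \cite{Bo99}.

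\begin{lemma}\label{lem:binomial}
Let $1\le k\le n$, and let $H(\alpha)$ be the probability that a binomial variable with parameters $n$ and $\alpha$ is at least $k$. Then $H(1-H)\le3n^{-1/2}H'$ on $(0,1)$.
\end{lemma}

\begin{proof}
The function $H$ is the distribution function of the $k$-th smallest of $n$ independent uniform variables on $[0,1]$. Its density $h=H'$ is proportional to $\alpha^{k-1}(1-\alpha)^{n-k}$, and its variance is
\[
 \frac{k(n+1-k)}{(n+1)^2(n+2)}\le\frac1{4n}.
\]
By Chebyshev's inequality, some interval of length $2/\sqrt n$ has mass at least $3/4$. So $\sup h\ge\sqrt n/3$. The derivative of $h\circ H^{-1}$ is $(\log h)'\circ H^{-1}$, which is non-increasing. Hence $h\circ H^{-1}$ is concave and non-negative on $(0,1)$. It follows that $h\ge\min\{H,1-H\}\sup h$.
\end{proof}

By a trigonometric polynomial on $\R^N$ we mean a finite linear combination of the functions $y\mapsto e^{i\xi\cdot y}$, $\xi\in\R^N$. The second lemma is a variant of Helly's selection theorem.

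\begin{lemma}\label{lem:helly}
Let $X_n$ be random vectors in $\R^N$ that converge in law to a vector $X$ with a density. Let $\psi_n\colon\R^N\to\R$ be coordinatewise increasing, with $\sup_n\mathrm E|\psi_n(X_n)|^3<\infty$. For every $\eps>0$ there is a trigonometric polynomial $T$ such that $\mathrm E|\psi_n(X_n)-T(X_n)|^2\le\eps^2$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Truncation to $[-B,B]$ changes $\psi_n(X_n)$ by at most $cB^{-1/2}$ in $L^2$. So we may assume that the $\psi_n$ are uniformly bounded. Pass to a subsequence along which $\psi_n$ converges on $\mathbb Q^N$, to a function $\psi$ say. Put
\[
 \psi_-(y)=\sup_{w<y}\psi(w),\qquad\psi_+(y)=\inf_{w>y}\psi(w),
\]
where $w\in\mathbb Q^N$ and the inequalities are strict in every coordinate. Each line parallel to $(1,\dots,1)$ contains at most countably many points with $\psi_-<\psi_+$. Hence $\psi_-=\psi_+$ almost everywhere. At every point $y$ where they agree, $y_n\to y$ implies $\psi_n(y_n)\to\psi_-(y)$. By the extended continuous mapping theorem,
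\[
 \mathrm E|\psi_n(X_n)-T(X_n)|^2\longrightarrow\mathrm E|\psi_-(X)-T(X)|^2
\]
for every trigonometric polynomial $T$. These polynomials are dense in $L^2$ of the law of $X$, which finishes the proof.
\end{proof}

\end{document}
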